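\documentclass[11pt]{article}
\usepackage{fullpage,times}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[ruled]{algorithm}
\usepackage{algorithmic}
\usepackage{enumerate}
\usepackage[colorlinks=true,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\title{The Round Complexity of Envy-Free Cake Cutting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the division of a cake among $n$ agents when queries can be asked in parallel. A proportional division can be found in a single round, whereas the known envy-free protocols proceed through long sequences of dependent steps. How much of this interaction is necessary?

We show that the randomized round complexity of exact envy-free cake cutting is $\Theta(\log n)$. Specifically, we design a protocol that divides the entire cake without envy in $4\log_2 n$ rounds, using polynomially many Robertson-Webb queries, and we prove that $\Omega(\log n)$ rounds are needed no matter how large a bound is placed on the number of queries. We then show that every bounded deterministic protocol needs $\Omega(n)$ rounds, so randomization gives an exponential saving. Our deterministic lower bound uses nested grids like those that Br\^anzei, Caragiannis, Kurokawa, and Procaccia used to construct equilibria of cake cutting games.
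\end{abstract}

\section{Introduction}

How many times must a mediator consult a group of agents before it can divide a resource fairly among them? The standard setting for such questions is \emph{cake cutting}, in which a divisible good is valued differently by different agents, and a protocol learns about these values through queries~\cite{RW98}. A division is \emph{proportional} if each of the $n$ agents believes that it has received at least $1/n$ of the cake, and \emph{envy-free} if each agent believes that no one has received more than it has.

The cost of a protocol is usually taken to be its number of queries. By this measure envy-freeness has recently become tractable: ten years after the first bounded protocol~\cite{AM16}, we have protocols that ask polynomially many queries~\cite{MS26,FH26,Aziz26}. But agents can answer many queries at once, and then the duration of a protocol is its number of \emph{rounds}. For proportionality one round is enough~\cite{BBKP14,BPR20}. For envy-freeness one round is not enough~\cite{BBKP14}, and, to our knowledge, nothing was known between this bound and the polynomial upper bounds.

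To see where the difficulty lies, let one agent cut the cake into $n$ pieces that it values equally, and let the others evaluate them. If everyone agrees, we are done after two rounds. Suppose instead that two agents both find one piece too large, by a tiny amount $\delta$. We can trim that piece and share out the trimming. This calls for new cuts, which may expose a disagreement involving two other agents, of a size much smaller than $\delta$. Repairing that disagreement calls for further cuts, and so on.

Must a protocol discover these disagreements one after another, or can it anticipate them? We find that the answer depends on whether the protocol may toss coins.

\subsection{Model and Results}

We work in the Robertson-Webb model, with queries grouped into rounds (Section~\ref{sec:model}). The whole cake must be allocated, envy-freeness is exact, and pieces may be disconnected. In Section~\ref{sec:rand} we determine the round complexity of randomized protocols up to a constant factor.
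\begin{itemize}
\item We give a protocol that uses at most $4\log_2 n$ rounds and polynomially many queries. It finds an envy-free allocation with probability at least $1-1/n$, and otherwise reports failure.
\item We prove that a protocol with at most $(\log_2 n-1)/4$ rounds almost always fails on some input, whatever its bound on the number of queries.
\end{itemize}
In Section~\ref{sec:det} we prove that a bounded deterministic protocol needs more than $(n-5)/8$ rounds. In other words, without coins an adversary can sustain the above process for a linear number of steps.

Our proofs have parallels with an idea of Br\^anzei, Caragiannis, Kurokawa, and Procaccia~\cite{BCKP16}, who study strategic behavior and do not consider rounds. To construct approximate equilibria, they attach to the steps of a protocol a sequence of \emph{nested grids}, map any play on the continuous cake onto these grids while preserving the order of the cuts, and reason backward through the discrete game, losing a little value at each step. We use such grids to choose the scales in our deterministic lower bound. Both of our lower bounds map the output of a protocol backward onto coarser and coarser grids, and show that too little value is lost for the output to be envy-free. Our protocol solves an idealized problem on a grid, carries the solution over to the cake, and corrects the error on a finer grid.

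\subsection{Related Work}

Aziz and Mackenzie~\cite{AM16} gave the first bounded envy-free protocol for any number of agents, and Ye and Bai~\cite{YB26} brought the number of queries down to $n^{O(1)}2^n$. Polynomial bounds were obtained in expectation by Mackenzie and Suzuki~\cite{MS26} and by Farhadi and Hajiaghayi~\cite{FH26}, and deterministically by Aziz~\cite{Aziz26}. These protocols build up irrevocable advantages~\cite{BT95} in consecutive iterations, and we know of no sublinear bound on their number of rounds. We make no attempt to compete with the best of them on the number of queries. The $\Omega(n^2)$ query lower bounds~\cite{Pro09,FH26} say nothing about rounds.

The closest work in terms of the question is that of Balkanski et al.~\cite{BBKP14}, who show that simultaneous protocols can achieve proportionality and approximate envy-freeness, but not exact envy-freeness. Br\^anzei, Paparas, and Recker~\cite{BPR20} study the tradeoff between rounds and queries for proportionality.

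The closest work in terms of technique is the compensation framework of Mackenzie and Suzuki~\cite{MS26}, as developed by Farhadi and Hajiaghayi~\cite{FH26}. From it we borrow the use of small witness pieces to create slack in an assignment problem, the payment of subsidies in cake, and an exchangeability argument for random cuts. Witnesses of maximum determinant appear in~\cite{FH26}; the version we use is the barycentric spanner of Awerbuch and Kleinberg~\cite{AK08}. Splitting the agents into groups that recurse on separate parts of the cake goes back to the unbounded protocol of Robertson and Webb (see~\cite{RW98}). What is new in our protocol is that, in a constant number of rounds, it hands \emph{all} of the remaining cake to groups of at most \emph{half} the size.

\section{The Model}
\label{sec:model}

The cake is $[0,1]$ and the set of agents is $N=\{1,\ldots,n\}$, with $n\ge2$. Agent $i$ has a valuation $V_i$ given by a non-negative integrable density, with $V_i([0,1])=1$. We write $F_i(x)=V_i([0,x])$. A \emph{piece} is a finite union of intervals, and $|S|$ is the length of the piece $S$. We ignore the endpoints of intervals.

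An \emph{allocation} is a partition of the entire cake into pieces $A_1,\ldots,A_n$. It is \emph{envy-free} if $V_i(A_i)\ge V_i(A_j)$ for all $i,j\in N$. In that case $V_i(A_i)\ge1/n$ for all $i$.

\subsection{Protocols in Rounds}

A protocol has two kinds of queries at its disposal~\cite{RW98}:
\begin{itemize}
\item $\mathit{Evaluate}_i(x,y)$ returns $V_i([x,y])$.
\item $\mathit{Cut}_i(x,\alpha)$ returns the leftmost $y\ge x$ with $V_i([x,y])=\alpha$, provided that $\alpha\le V_i([x,1])$.
\end{itemize}
In each \emph{round} the protocol submits a batch of queries, chosen on the basis of the answers from earlier rounds, and then receives all of the answers. Computation between rounds is free, and a randomized protocol may draw uniform real numbers. At the end the protocol either reports failure, or outputs an allocation whose cut points have all appeared in queries or answers. (The last requirement costs at most one round.)

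An \emph{$(R,K)$-protocol} is one that never uses more than $R$ rounds or more than $K$ queries. In our lower bounds $K$ may be any function of $n$.

\subsection{Grids and Elementary Queries}

A \emph{grid} is a finite subset of $[0,1]$ that contains $0$ and $1$. Its \emph{cells} are the intervals between consecutive points.

The inputs in our lower bounds have strictly positive densities, so each $F_i$ is invertible. It is then convenient to use \emph{elementary} queries: a \emph{value query} $(i,x)$ returns $F_i(x)$, and a \emph{quantile query} $(i,\beta)$ returns $F_i^{-1}(\beta)$. The \emph{point} of the query is $x$ or $F_i^{-1}(\beta)$, respectively. An \emph{Evaluate} query amounts to two value queries, and a \emph{Cut} query to a value query followed by a quantile query. Hence an $(R,K)$-protocol can be simulated with $T=2R$ rounds of elementary queries, whose points form a grid of size at most $M=2K+2$.

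\section{Randomized Protocols}
\label{sec:rand}

\subsection{Logarithmically Many Rounds Suffice}

The disagreements in the example of the introduction stay hidden because the protocol has not yet made the cuts that reveal them. A randomized protocol can sample many cuts in advance. Any cut that it later makes at a random position is then unlikely to reveal more than the sample did. This leads to our first main result.

\begin{theorem}
\label{thm:upper}
There is a randomized protocol with at most $4\log_2 n$ rounds and $O(n^{17}\log n)$ queries that, on every input, outputs an envy-free allocation with probability at least $1-1/n$, and otherwise reports failure.
\end{theorem}

The proof appears in Appendix~\ref{app:upper}. The protocol is recursive, and one level of the recursion is outlined as Algorithm~\ref{alg:step}. It is run by a group of agents who hold nearly envy-free bundles and still have a \emph{reservoir} of cake to divide.

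\begin{algorithm}[t]
\caption{One level of the recursion, for a group $G$ with reservoir $C$.}
\label{alg:step}
\begin{algorithmic}[1]
\STATE \emph{Rounds 1 and 2:} Every member marks evenly spaced points and random points of $C$. Every member evaluates the resulting cells.
\STATE Set aside a few \emph{witness} cells. Let $d(i,j)$ be the largest disagreement between $i$ and $j$ on any other cell.
\STATE Choose a central agent $r$. Form subgroups of agents who are much closer to each other than to $r$.
\STATE Assign the old bundles and the witnesses, with subsidies, so that no one is envious and agents $i,j$ in different subgroups have an advantage over each other that is a large multiple of $d(i,j)$.
\STATE \emph{Rounds 3 and 4:} Arrange the other cells in a circle. Starting from a random point, $r$ cuts the circle into a payment for each member and a reservoir for each subgroup. Every member evaluates these pieces.
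\STATE Recurse on all subgroups in parallel.
\end{algorithmic}
\end{algorithm}

Intuitively, three quantities are kept in order. Agent $i$ sees an error of about $d(i,r)$ in the cuts made by $r$. The reservoir of its subgroup is much larger than this error, so the error can be repaired at the next level. Its advantage over the other subgroups is much larger than their reservoirs, so it does not care how they are divided. All three quantities scale with the distances between agents, which is why it does not matter how small or how varied these distances are.

\subsection{Logarithmically Many Rounds Are Necessary}

The recursion above follows a hierarchy of agents who are more and more alike. Our second result says that, when the hierarchy is a balanced tree, a protocol can descend only a constant number of its levels per round.

\begin{theorem}
\label{thm:lower}
Let $4R+1\le\log_2 n$. For every $K$, every randomized $(R,K)$-protocol, and every $p>0$, there is an input with piecewise constant densities in $[1/2,3/2]$ on which the protocol outputs an envy-free allocation with probability less than $p$.
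\end{theorem}

We defer the proof to Appendix~\ref{app:lower}. It places the agents at the leaves of a binary tree, and lets each node add random noise to the valuations below it. The noise lives on nested grids, one for each depth. A new cut between two subtrees cannot be exact for both of them, and the subtree that is surprised by it has no time left to share the surprise among its members. The boundaries between large subtrees must therefore have been drawn early, and backward induction shows that the top boundary was drawn before the protocol began.

Now consider protocols that always output an envy-free allocation, and whose expected number of queries is bounded by a function of $n$. Restarting the protocol of Theorem~\ref{thm:upper} upon failure gives such a protocol, with $O(\log n)$ rounds in expectation. Conversely, stop any such protocol after $R=\lfloor(\log_2n-1)/4\rfloor$ rounds or $K$ queries, for a large $K$. By Markov's inequality and Theorem~\ref{thm:lower}, there are inputs on which it needs more than $R$ rounds with probability arbitrarily close to $1$. We conclude that \emph{the optimal expected number of rounds is $\Theta(\log n)$}.

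\section{Deterministic Protocols}
\label{sec:det}

It is natural to ask whether the random marks in Algorithm~\ref{alg:step} could be replaced by a sufficiently fine fixed grid. They cannot, and the loss is exponential.

\begin{theorem}
\label{thm:det}
Let $8R+5\le n$. For every $K$ and every deterministic $(R,K)$-protocol, there is an input with piecewise constant densities in $[2/3,4/3]$ on which the protocol does not output an envy-free allocation.
\end{theorem}

The proof, given in Appendix~\ref{app:det}, uses an adversary that spends four agents on each round of elementary queries. These agents answer as if they were uniform until their round arrives, and then deviate slightly at every new cut. The possible sizes of the deviations come from nested grids on a logarithmic scale. As in~\cite{BCKP16}, each grid leaves room between consecutive points for all of the later steps.

Both lower bounds rely on extremely small differences between valuations. This is unavoidable, since approximate envy-freeness can be achieved in one round~\cite{BBKP14}. We do not know whether Theorem~\ref{thm:det} is tight; deterministic protocols with polynomially many rounds exist~\cite{Aziz26}, and it remains open whether $O(n)$ rounds suffice. It would also be interesting to determine how few queries are compatible with $O(\log n)$ rounds.

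\begin{thebibliography}{99}
\small
\bibitem{AK08} B.~Awerbuch and R.~Kleinberg. Online linear optimization and adaptive routing. \emph{J. Comput. Syst. Sci.}, 74(1), 2008.
\bibitem{Aziz26} H.~Aziz. A deterministic polynomial-query protocol for envy-free cake cutting. arXiv:2611.30002, 2026.
\bibitem{AM16} H.~Aziz and S.~Mackenzie. A discrete and bounded envy-free cake cutting protocol for any number of agents. In \emph{FOCS}, 2016.
\bibitem{BBKP14} E.~Balkanski, S.~Br\^anzei, D.~Kurokawa, and A.~D. Procaccia. Simultaneous cake cutting. In \emph{AAAI}, 2014.
\bibitem{BT95} S.~J. Brams and A.~D. Taylor. An envy-free cake division protocol. \emph{Amer. Math. Monthly}, 102(1), 1995.
\bibitem{BCKP16} S.~Br\^anzei, I.~Caragiannis, D.~Kurokawa, and A.~D. Procaccia. An algorithmic framework for strategic fair division. In \emph{AAAI}, 2016. arXiv:1307.2225.
\bibitem{BPR20} S.~Br\^anzei, D.~Paparas, and N.~Recker. Searching, sorting, and cake cutting in rounds. arXiv preprint, 2020.
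\bibitem{DGS86} G.~Demange, D.~Gale, and M.~Sotomayor. Multi-item auctions. \emph{J. Political Economy}, 94(4), 1986.
\bibitem{FH26} A.~Farhadi and M.~Hajiaghayi. The query complexity of envy-free division: Cake, chores, and mixed resources. arXiv:2611.11424, 2026.
\bibitem{GS80} V.~S. Grinberg and S.~V. Sevast'yanov. Value of the Steinitz constant. \emph{Funct. Anal. Appl.}, 14(2), 1980.
\bibitem{HS19} D.~Halpern and N.~Shah. Fair division with subsidy. In \emph{SAGT}, 2019.
\bibitem{MS26} S.~Mackenzie and M.~Suzuki. Exact envy-free cake cutting with polynomial expected queries. arXiv:2610.28535, 2026.
\bibitem{Pro09} A.~D. Procaccia. Thou shalt covet thy neighbor's cake. In \emph{IJCAI}, 2009.
\bibitem{RW98} J.~Robertson and W.~Webb. \emph{Cake-Cutting Algorithms: Be Fair If You Can}. A.~K. Peters, 1998.
\bibitem{YB26} Q.~Ye and Y.~Bai. Cutting down the tower: Single-exponential envy-free cake cutting. arXiv:2609.05191, 2026.
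\end{thebibliography}

\appendix

\section{Proof of Theorem~\ref{thm:upper}}
\label{app:upper}

We use the parameters
\[
Q=16n^3,\qquad H=9nQ,\qquad L=64n^2H,\qquad q=n^3L,\qquad m=8n^6q=O(n^{15}).
\]
Whenever a group of agents works on a piece, the protocol knows each member's value for each interval of that piece. We may therefore lay the intervals end to end, in any order, and treat the piece as one interval. Making a mark of prescribed value takes one \emph{Cut} query, and updating the records takes one \emph{Evaluate} query per member in the following round.

\begin{definition}
A \emph{task} consists of a group $G\subseteq N$, bundles $(B_i)_{i\in G}$, and a reservoir $C$, all pieces being disjoint, such that for all $i,j\in G$,
\[
V_i(C)>0\qquad\text{and}\qquad V_i(B_j)-V_i(B_i)\le V_i(C)/Q.
\]
An \emph{extension} gives each member a different bundle together with a part of $C$. A \emph{solution} is an extension that uses all of $C$ and is envy-free within $G$.
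\end{definition}

The following lemma is the formal version of Algorithm~\ref{alg:step}.

\begin{lemma}
\label{lem:step}
There is a four-round procedure that, given a task with $|G|\ge2$, makes at most $4m|G|$ marks and reports failure with probability at most $1/n^2$. Otherwise it returns an extension $(A_i)_{i\in G}$, a partition $G_0,G_1,\ldots$ of $G$, and a partition $C_0=\emptyset,C_1,\ldots$ of the unused part of $C$, such that:
\begin{enumerate}[(1)]
\item There is no envy within $G_0$.
\item For $g\ge1$, we have $|G_g|\le|G|/2$, and $G_g$ with bundles $(A_i)_{i\in G_g}$ and reservoir $C_g$ is a task.
\item If $i\in G_g$, $j\in G_h$, and $g\ne h$, then $V_i(A_i)\ge V_i(A_j)+V_i(C_h)$.
\end{enumerate}
\end{lemma}

Let us first see why this implies the theorem. We start with $G=N$, empty bundles, and $C=[0,1]$. A task with one agent is solved by giving it everything. For a larger task we apply Lemma~\ref{lem:step}, let the members of $G_0$ keep their pieces, and solve the new tasks in parallel.

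The result is a solution. Indeed, there is no envy within a subgroup. Every agent $i$ ends up with value at least $V_i(A_i)$, because some member of its subgroup receives all of $A_i$. Every member of another subgroup $G_h$ ends up with a subset of $A_j\cup C_h$ for some $j\in G_h$, which $i$ does not envy by (3).

The recursion has at most $\log_2n$ levels. Each level makes at most $4mn$ marks, at $n+1$ queries each, for a total of $O(n^{17}\log n)$ queries. The groups of size at least two form a laminar family of distinct sets, so there are fewer than $n$ of them, and the probability of failure is below $1/n$.

It remains to prove Lemma~\ref{lem:step}. We need three tools. The first is the Steinitz lemma in the form of~\cite{GS80}: \emph{for any norm on $\mathbb R^k$, a finite family of vectors of norm at most $1$ whose sum is zero can be ordered so that every partial sum has norm at most $k$.} The second selects witnesses.

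\begin{lemma}
\label{lem:peel}
From any finite family of vectors in $\mathbb R^k$, $k\le n$, and for any integer $t\geq1$, one can select at most $tn$ members with the following property. For every linear functional $f$ and every unselected member $z$ with $f(z)\ne0$, at least $t$ selected members $w$ satisfy $|f(w)|\ge|f(z)|/n$.
\end{lemma}
\begin{proof}
Repeat $t$ times: among the remaining vectors, select and remove a basis of their span that has maximum volume. By Cramer's rule, an unselected $z$ is a combination of the members of each such basis with coefficients in $[-1,1]$. Each basis therefore contains a suitable $w$.
\end{proof}

The third tool turns witnesses into advantages. Given disjoint pieces $(Y_a)_{a\in G}$ and real \emph{subsidies} $(p_a)_{a\in G}$, define the \emph{margins}
\[
\sigma_{ab}=V_a(Y_a)+p_a-V_a(Y_b)-p_b.
\]
We call $(Y,p)$ \emph{stable} if all margins are non-negative. When we combine two such pairs on disjoint parts of the cake, by taking unions and adding subsidies, the margins add up. The next proof adapts the argument behind the auction of Demange, Gale, and Sotomayor~\cite{DGS86}.

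\begin{lemma}
\label{lem:gadget}
Let $i,j\in G$ and $\delta>0$. Suppose each of $n$ disjoint pieces $c$ satisfies $V_i(c)-V_j(c)\ge2\delta$. Then there is a stable $(Y,p)$ in which each $Y_a$ is one of these pieces or is empty, $-V_a(Y_a)\le p_a\le0$ for all $a$, and $\sigma_{ij},\sigma_{ji}\ge\delta$.
\end{lemma}
\begin{proof}
Given $u\in\mathbb R^G$, say that $a$ \emph{wins} $c$ if $a$ maximizes $V_a(c)-u_a$. Let $\mathcal U$ be the set of vectors $u\ge0$ with $u_j=0$ and $u_i\le\delta$ for which the agents with $u_a>0$ can be given distinct pieces that they win. If $a$ wins $c$, then comparison with $j$ gives $u_a\le V_a(c)$. So $\mathcal U$ is bounded; it is also closed, and contains $0$. Choose $u\in\mathcal U$ maximizing $\sum_au_a$.

We claim that $u_i=\delta$. Agent $j$ wins no piece, since $i$ beats it on all of them. Hence there is an inclusion-minimal nonempty set $S\subseteq G\setminus\{j\}$ such that at least $|S|$ pieces have all their winners in $S$. Call these pieces \emph{internal}. For nonempty $S'\subseteq S$, minimality shows that at most $|S\setminus S'|$ internal pieces have no winner in $S'$, so at least $|S'|$ of them have one. By Hall's theorem, the members of $S$ can be given distinct internal pieces that they win. If $u_i<\delta$, raise $u_a$ by the same small amount for all $a\in S$. Internal pieces keep their winners. Agents outside $S$ hold pieces that are not internal, and still win them. The new vector thus lies in $\mathcal U$, a contradiction.

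Let $Y_a$ be the piece given to $a$ if $u_a>0$, let $Y_a=\emptyset$ otherwise, and put $p_a=u_a-V_a(Y_a)$. The bounds on $p_a$ hold. Moreover $\sigma_{ab}=u_a-u_b+V_b(Y_b)-V_a(Y_b)\ge0$, because either $b$ wins $Y_b$, or $Y_b=\emptyset$ and $u_b=0$. Finally, $\sigma_{ij}=\delta$ and $\sigma_{ji}=V_i(Y_i)-V_j(Y_i)-\delta\ge\delta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
We describe the procedure step by step, then prove the three properties, and finally bound the probability of failure.

\medskip\noindent\emph{Rounds 1 and 2.}
Each $i\in G$ marks $C$ at the multiples of $V_i(C)/m$, and at $m$ independent values drawn uniformly from $[0,V_i(C)]$. The marks divide $C$ into cells, which all members evaluate. Apply Lemma~\ref{lem:peel} with $t=q$ to the vectors $(V_i(c))_{i\in G}$ of the cells $c$. The selected cells are the \emph{witnesses}, and the others form the \emph{pool} $P$.

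There are at most $qn$ witnesses, so $V_i(P)\ge V_i(C)/2$. Rescale each valuation so that $V_i(P)=1$; this affects none of the claims of the lemma. Now every cell is worth at most $2/m$ to every member, and the envy among the old bundles is at most $2/Q$. Define the pseudometric
\[
d(i,j)=\max_{c\text{ a pool cell}}|V_i(c)-V_j(c)|\ \le\ 2/m.
\]

\medskip\noindent\emph{Subgroups.}
For $a\in G$, let $\rho(a)$ be the least radius of a closed ball around $a$ that contains more than half of $G$. Let $r$ minimize $\rho$, and write $e_i=d(i,r)$. Put $G_0=\{i:e_i=0\}$. Join two agents $i,j\notin G_0$ by an edge if $d(i,j)\le\max(e_i,e_j)/(8n)$, and let $G_1,G_2,\ldots$ be the connected components. Write $E_g=\max_{i\in G_g}e_i$.

For $g\ge1$, the diameter of $G_g$ is at most $E_g/8$, so $e_i\ge7E_g/8$ for all $i\in G_g$. If $G_g$ contained more than half of $G$, then its members would have $\rho\le E_g/8$, while $\rho(r)\ge7E_g/8$. This contradicts the choice of $r$, so $|G_g|\le|G|/2$.

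If $i\in G_g$ and $j\in G_h$ with $g\ne h$, then either there is no edge between them, or one is in $G_0$ and $d(i,j)=\max(e_i,e_j)$. In both cases
\begin{equation}
\label{eq:far}
d(i,j)\ge\max(E_g,E_h)/(16n)>0.
\end{equation}

\medskip\noindent\emph{The idealized allocation.}
We combine stable pairs of three kinds.
\begin{enumerate}[(a)]
\item For each pair $\{i,j\}$ from different subgroups, apply Lemma~\ref{lem:gadget} $L$ times with $\delta=d(i,j)/(2n)$, each time to $n$ new witnesses. This is possible: by Lemma~\ref{lem:peel}, at least $q$ witnesses have $|V_i(c)-V_j(c)|\ge d(i,j)/n$, and all pairs together use at most $q/2$ witnesses. So at least $2n$ of them are still available, and on $n$ of these the difference has the same sign. (We exchange $i$ and $j$ if it is negative.)
\item Give each witness $c$ that no one has received to a member $a$ who values it most, with subsidy $-V_a(c)$ for $a$ and $0$ for the others. This is stable.
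\item Reassign the old bundles so as to maximize the sum of values. Each member gains at most $2/Q$ and the total gain is non-negative, so each loses at most $2(n-1)/Q$, and envy is now at most $2n/Q$. Weight each arc $(a,b)$ by the envy of $a$ for $b$, which may be negative. There is no cycle of positive weight. As in~\cite{HS19}, let the subsidy of $a$ be the largest weight of a (possibly empty) path starting at $a$. This is stable, with subsidies in $[0,2n^2/Q]$.
\end{enumerate}
Let $(Y,p)$ be the combination. It is stable, it allocates all old bundles and all witnesses, and $|p_a|\le2n^2/Q+2qn/m\le1/(6n)$ for all $a$. By (a) and~\eqref{eq:far},
\begin{equation}
\label{eq:margin}
\sigma_{ij}\ge\frac{L\,d(i,j)}{2n}\ge2H\max(E_g,E_h)\qquad\text{for }i\in G_g,\ j\in G_h,\ g\ne h.
\end{equation}
Since $\sum_gHE_g\le2nH/m\le1/6$, the number $\lambda$ defined by
\[
\sum_{a\in G}(\lambda+p_a)+\sum_{g\ge1}HE_g=1
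\]
is at least $2/(3n)$. Thus all terms on the left are positive.

\medskip\noindent\emph{Rounds 3 and 4.}
Associate with each pool cell $c$ the vector $\big((V_i(c)-V_r(c))/e_i\big)_{i\in G\setminus G_0}$. These vectors have entries in $[-1,1]$, and they sum to zero because $V_i(P)=1$ for all $i$. Order the pool cells by the Steinitz lemma. Then every initial segment $S$ of whole cells satisfies $|V_i(S)-V_r(S)|\le ne_i$ for all $i\in G$; for $i\in G_0$ this is trivial.

Close the ordered pool into a circle, which has $V_r$-length $1$. Starting from a uniformly random position, agent $r$ cuts it into consecutive arcs: an arc $Z_a$ of value $\lambda+p_a$ for each $a\in G$, and an arc $C_g$ of value $HE_g$ for each $g\ge1$. These at most $2|G|$ cuts are all requested in round 3, and evaluated in round 4.

For a point $y$, let $z(y)$ be the part of its cell that lies to the left of $y$. The procedure reports failure unless every cut $y$ satisfies
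\begin{equation}
\label{eq:check}
|V_i(z(y))-V_r(z(y))|\le ne_i\qquad\text{for all }i\in G.
\end{equation}
Otherwise it returns $A_a=Y_a\cup Z_a$ and the reservoirs $C_g$.

\medskip\noindent\emph{Correctness.}
By~\eqref{eq:check}, $V_i$ and $V_r$ differ by at most $2ne_i$ on the initial segment that ends at any cut. They agree on $P$, so they differ by at most $4ne_i$ on each arc. Hence, for $i\in G_g$ and all $j$ and $h\geq1$,
\[
V_i(A_i)-V_i(A_j)\ge\sigma_{ij}-8nE_g\qquad\text{and}\qquad|V_i(C_h)-HE_h|\le4nE_g.
\]
Property (1) follows because $E_0=0$. For $g\ge1$, envy within $G_g$ is at most $8nE_g$, while $V_i(C_g)\ge(H-4n)E_g\ge8nQE_g>0$. This proves (2). For (3) it suffices that $\sigma_{ij}\ge HE_h+12nE_g$, which follows from~\eqref{eq:margin}.

\medskip\noindent\emph{The probability of failure.}
Call a point $y\in C$ \emph{regular} if, for every linear functional $f$ of the value vectors, $|f(z(y))|\le n|f(c)|$ for some pool cell $c$. A regular cut satisfies~\eqref{eq:check}.

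Fix $a\in G$, and let $y$ be one more random mark of $a$, independent of round 1. Add $y$ to the marks, and apply Lemma~\ref{lem:peel} to the new cells with $t=qn+3$, using a fixed tie-breaking rule. If $z(y)$ is not selected, then $y$ is regular. Indeed, for any $f$ with $f(z(y))\ne0$, there are $qn+3$ new cells $c$ with $|f(c)|\ge|f(z(y))|/n$. At most two of them are the parts of the cell that $y$ splits, and at most $qn$ are witnesses, so one is a pool cell.

The new cells depend symmetrically on the $m+1$ random marks of $a$. These marks are independent and identically distributed, and almost surely they are the right endpoints of distinct cells. So $z(y)$ is selected with probability at most $(qn+3)n/(m+1)\le2qn^2/m$. In other words, the irregular points make up an expected fraction of at most $2qn^2/m$ of $V_a(C)$.

Given rounds 1 and 2, each cut of round 3 is distributed according to $V_r$ on $P$, and $V_r(P)\ge V_r(C)/2$. Summing over the at most $n$ candidates for $r$ and the at most $2n$ cuts, the probability that some cut is irregular is at most $n\cdot2n\cdot2\cdot2qn^2/m=1/n^2$.
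\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}
\label{app:lower}

We pass to $T=2R$ rounds of elementary queries, and regard $0$ and $1$ as the points of two queries of round $0$, so that there are at most $M$ queries. Let $X_t$ be the grid formed by the points of rounds $0,\ldots,t$. We construct a random input with a parameter $\epsilon$, and show that for any fixed coins the protocol succeeds with probability at most $\epsilon$ times a function of $n$ and $K$. Averaging over the coins then proves the theorem. Throughout, $1/\epsilon$ is an integer that is sufficiently large in terms of $n$ and $K$.

Take a complete binary tree of depth $D=\lfloor\log_2n\rfloor\ge2T+1$, and place the agents at its leaves, at least one at each leaf. Let $n_v$ be the number of agents below node $v$. For $\ell\ge1$ put
\[
c_\ell=\epsilon^{3\ell},\qquad a_\ell=\epsilon c_\ell.
\]
The multiples of $c_\ell$ form the $\ell$-th of a sequence of nested grids. For $0<k<1/c_\ell$, let $\Lambda_{\ell,k}(x)=\max(0,1-|x/c_\ell-k|)$ be the \emph{hat} at the $k$-th point of this grid. Each node $v$ of depth $\ell\ge1$ has the noise
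\[
g_v=a_\ell\sum_k\theta_{v,k}\Lambda_{\ell,k},
\]
where all $\theta_{v,k}$ are independent and uniform on $[0,1]$. Let $F_v(x)$ be $x$ plus the sum of $g_u(x)$ over the nodes $u$ of positive depth on the path from the root to $v$, and let $V_v$ be the corresponding valuation. An agent at leaf $v$ has valuation $V_v$. All densities lie within $D\epsilon\le1/2$ of $1$. If agent $i$ is below a node $v$ of depth $\ell$, then
\begin{equation}
\label{eq:close}
0\le F_i-F_v\le2a_{\ell+1}.
\end{equation}

A \emph{$v$-query} is a quantile query to an agent below $v$. Fix a round $t\geq1$. A coordinate $\theta_{v,k}$ is \emph{fresh} if its hat vanishes on $X_{t-1}$. Changing fresh coordinates does not change any $F_i$ on $X_{t-1}$, and each $F_i$ is strictly increasing, so it does not change the first $t-1$ rounds.

By the \emph{conditioning for $(t,v)$} we mean conditioning on all of the noise other than the fresh coordinates of $v$. By the preceding remark, these coordinates then remain independent and uniform. The conditioning determines the first $t-1$ rounds, the queries of round $t$, and the points of those queries of round $t$ that are not $v$-queries.

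We start with two lemmas. The first says that different subtrees do not cut at nearly the same new point.

\begin{lemma}
\label{lem:apart}
With probability at least $1-16nTM^2\epsilon$, the following holds for every round $t\geq1$ and every node $v$ of depth $\ell\ge1$. If $x$ is the point of a $v$-query of round $t$, and $x'$ is the point of a query of round $t$ that is not a $v$-query, and $x'$ has distance at least $2c_\ell$ from $X_{t-1}$, then $|x-x'|>\epsilon a_\ell$.
\end{lemma}
\begin{proof}
Apply the conditioning for $(t,v)$, which determines $x'$. Let $(i,\beta)$ be the $v$-query. Some hat of depth $\ell$ has value at least $1/2$ at $x'$, and its coordinate is fresh. Hence $F_i(x')$ has a probability density bounded by $2/a_\ell$. If $|x-x'|\le\epsilon a_\ell$, then $|F_i(x')-\beta|\le2\epsilon a_\ell$, which has probability at most $8\epsilon$. Now take a union bound over rounds, nodes, and pairs of queries.
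\end{proof}

For an internal node $u$ of depth $\ell\ge1$ with children $u0$ and $u1$, let $\Gamma_u$ be the set of differences of two numbers from $\{0,1/n_{u0},-1/n_{u1}\}$. It has at most seven elements, all in $[-2,2]$. A \emph{form} for $(t,u)$ assigns a coefficient $\gamma_s\in\Gamma_u$ to each query $s$ of rounds $0,\ldots,t$. Writing $x_s$ for the point of $s$, define
\[
\Phi=\sum_s\gamma_sF_u(x_s),\qquad
\lambda_k=\sum_{\substack{s\text{ in round }t,\\ s\text{ not a }u\text{-query}}}\gamma_s\Lambda_{\ell,k}(x_s).
\]
The form is \emph{exposed} if $|\lambda_k|\ge1/(2nM)$ for some fresh coordinate $\theta_{u,k}$.

\begin{lemma}
\label{lem:exposed}
With probability at least $1-136n^2TM^27^M\epsilon^2$, for every round $t\geq1$ and every internal node $u$ of depth $\ell\ge1$, every exposed form for $(t,u)$ has $|\Phi|>13Mc_{\ell+1}$.
\end{lemma}
\begin{proof}
Apply the conditioning for $(t,u)$, and fix a form. The $\lambda_k$ are determined, and so are the terms of $\Phi$ from earlier rounds. For a $u$-query $s=(i,\beta)$ of round $t$, \eqref{eq:close} gives $|F_u(x_s)-\beta|\le2a_{\ell+1}$. Therefore, up to an error of $4Ma_{\ell+1}$, $\Phi$ is a constant plus $a_\ell\sum_k\lambda_k\theta_{u,k}$, where the sum is over the fresh coordinates. If the form is exposed, this sum has a probability density bounded by $2nM/a_\ell$. So $|\Phi|\le13Mc_{\ell+1}$ has probability at most
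\[
2\cdot17Mc_{\ell+1}\cdot2nM/a_\ell=68nM^2\epsilon^2.
\]
A union bound over rounds, nodes, and the at most $7^M$ forms completes the proof.
\end{proof}

Assume from now on that the conclusions of both lemmas hold, and that the protocol outputs an envy-free allocation $A$. We will derive a contradiction by mapping $A$ backward onto the grids $X_t$.

A \emph{labeling of depth $\ell$} of a grid assigns a node of depth $\ell$ to each cell. Its \emph{error} is the length of the set of points whose owner in $A$ is not below the label of their cell.

\begin{lemma}
\label{lem:back}
For $t=T,T-1,\ldots,0$, the grid $X_t$ has a labeling of depth $2t+1$ with error at most $3Mc_{2t+1}$.
\end{lemma}
\begin{proof}
\emph{Base case}: The cut points of $A$ lie in $X_T$, so there is a labeling with error $0$.

\emph{Induction step}: Let $t\ge1$, put $\ell=2t-1$, and take a labeling of $X_t$ of depth $\ell+2$ with error at most $3Mc_{\ell+2}$. Associate each point of $X_t$ with one query that produced it, and give the other queries coefficient $0$ in the forms below.

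We first show that the labeling is balanced. Let $u$ be a node of depth $\ell+1$. For a cell $J$ of $X_t$, let $\varphi(J)$ be $1/n_{u0}$ if its label is $u0$, $-1/n_{u1}$ if its label is $u1$, and $0$ otherwise. Then
\[
\Phi_u=\sum_J\varphi(J)V_u(J)
\]
is the value of a form for $(t,u)$: the coefficient of a point is $\varphi$ of the cell to its left minus $\varphi$ of the cell to its right, where a missing cell counts as $0$.

By~\eqref{eq:close}, each agent below $u$ agrees with $V_u$ on every piece of $A$ to within $2Ma_{\ell+2}$. By envy-freeness, the $V_u$-values of the pieces of these agents are within $4Ma_{\ell+2}$ of one another. The same then holds for the two averages of these values, over the agents below $u0$ and below $u1$. Passing from $A$ to the labeling changes each average by at most twice the error. Thus $|\Phi_u|\le4Ma_{\ell+2}+12Mc_{\ell+2}\le13Mc_{\ell+2}$. By Lemma~\ref{lem:exposed}, \emph{the form $\Phi_u$ is not exposed}.

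The \emph{class} of a cell of $X_t$ is the ancestor of its label at depth $\ell$. Call the cell \emph{long} if its length is at least $2c_\ell$, and \emph{wide} if its length is at least $2c_{\ell+1}$. We claim that any two long cells inside the same cell of $X_{t-1}$ have the same class.

Suppose not. Then, going from one of them to the other, we find two wide cells $J$ and $J'$, of different classes $v$ and $v'$, with no wide cell between them. Let $S$ be the set of points of $X_t$ between $J$ and $J'$, including their inner endpoints. All points of $S$ have distance at least $2c_\ell$ from $X_{t-1}$, so they come from round $t$. The diameter of $S$ is at most $2Mc_{\ell+1}\le\epsilon a_\ell$. By Lemma~\ref{lem:apart}, $S$ cannot contain both the point of a $v$-query and the point of a $v'$-query. By symmetry, assume that it contains no point of a $v$-query.

Let $u$ be the parent of the label of $J$; it is a child of $v$. Then $\varphi(J')=0$, so the coefficients of the points of $S$ in $\Phi_u$ add up to $\pm\varphi(J)$, which has absolute value at least $1/n$. None of these points comes from a $u$-query. Consider the at most $2M$ hats of depth $\ell+1$ that are positive somewhere on $S$. They add up to $1$ on $S$. Since $J$ and $J'$ are wide, they vanish on $X_t\setminus S$, and in particular their coordinates are fresh. Hence their numbers $\lambda_k$ add up to $\pm\varphi(J)$, and one of them has absolute value at least $1/(2nM)$. So $\Phi_u$ is exposed, a contradiction that proves the claim.

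Now label each cell of $X_{t-1}$ by the common class of the long cells inside it, or arbitrarily if there are none. New errors arise only on cells that are not long. The error is therefore at most $3Mc_{\ell+2}+2Mc_\ell\le3Mc_\ell$.
\end{proof}

The grid $X_0$ has a single cell. By Lemma~\ref{lem:back}, the agents below one child of the root own a total length of at most $3Mc_1$. Each of them has value at most $6Mc_1<1/n$, which contradicts envy-freeness. \qed

\section{Proof of Theorem~\ref{thm:det}}
\label{app:det}

Again we pass to $T=2R$ rounds of elementary queries; some rounds may be empty. Since $4(T+1)\le n-1$, we can form disjoint \emph{teams} $1,\ldots,T+1$ of four agents each, with at least one agent left over. Each team consists of a \emph{plus pair} and a \emph{minus pair}. The agents outside all teams are uniform: they value each piece at its length.

\medskip\noindent\emph{Splits and charges.}
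The adversary maintains a grid, initially $\{0,1\}$, and refines it by \emph{splits}. A split $y$ divides a cell $I$ into a \emph{near part} $J_y$, with $0<|J_y|\le2|I|/3$, and a \emph{far part}. Each query causes at most one split, so there are at most $M$. The sequence of splits is divided into consecutive \emph{blocks} $1,\ldots,T+1$. When block $t$ is complete, each split $y$ in it is given a \emph{charge} $h_y>0$.

Team $t$ has an \emph{excess} $e_t(I)$ on each cell, starting with $e_t([0,1])=0$. When $y$ splits $I$, the near part gets excess $h_y$ if $y$ is in block $t$, and $0$ otherwise. The far part gets the rest of $e_t(I)$. We extend $e_t$ additively to unions of cells. The plus pair values a cell $I$ at $|I|+e_t(I)$, and the minus pair at $|I|-e_t(I)$. Splits preserve the values of existing cells, and team $t$ is uniform on the grid until block $t$ begins.

To choose the charges, put
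\[
B=10^M+M+2,\qquad \Gamma_{T+1}=100n3^M,\qquad \Gamma_t=\Gamma_{t+1}^{B+1}\quad(1\le t\le T).
\]
The integer powers of $\Gamma_1,\Gamma_2,\ldots$ form nested grids on a logarithmic scale. Let $\Omega_t$ be the set of all numbers
\[
n|S|-1-\sum_{y\text{ in blocks }1,\ldots,t-1}\alpha_yh_y,
\]
where $S$ is a union of cells at the end of block $t$, and $\alpha_y\in\{0,\pm1,\pm2\}$. Then $|\Omega_t|\le10^M$ and $\Omega_t\subseteq\Omega_{t+1}$. Importantly, $\Omega_t$ is known before the charges of block $t$ are chosen. We choose these charges to be distinct integer powers of $\Gamma_t$ such that
\begin{equation}
\label{eq:charge}
\Gamma_t^{-B}|J_y|\le h_y\le\Gamma_t^{-1}|J_y|\qquad\text{and}\qquad\Omega_t\cap[h_y/4,\,4nh_y]=\emptyset.
\end{equation}
This can be done because the first condition leaves at least $B-1$ powers, and each element of $\Omega_t$ and each other charge rules out at most one.

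Let $\rho$ be the largest ratio $|e_t(I)|/|I|$ over teams and cells. A far part has at least a third of the length of its cell, and at least half the length of the near part. So a split raises $\rho$ to at most $3\rho+2/\Gamma_{T+1}$, and at all times $\rho\le3^M/\Gamma_{T+1}\le1/3$.

\medskip\noindent\emph{The adversary.}
The queries of round $t$ are handled as follows.
\begin{enumerate}[(1)]
\item Add to the grid the point $x$ of every value query, and the point $\beta$ of every quantile query to an agent outside teams $1,\ldots,t$. For each new point, the shorter side is the near part. This completes block $t$, and its charges are chosen.
\item Answer all value queries according to the values of the cells. Answer each quantile query $(i,\beta)$ to an agent outside teams $1,\ldots,t$ by $\beta$.
\item Process the remaining quantile queries $(i,\beta)$ one by one. If $F_i(x)=\beta$ for a grid point $x$, answer $x$. Otherwise $F_i(a)<\beta<F_i(b)$ for some cell $[a,b]$. Split it with a near part of length $\min(\beta-F_i(a),F_i(b)-\beta)$, placed at the end that attains the minimum, and answer with the new point. These splits are the beginning of block $t+1$.
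\end{enumerate}
In step (3), the near part has length at most $V_i([a,b])/2\le2(b-a)/3$. It has no excess for the team of $i$, so the answer is correct. After round $T$, block $T+1$ is declared complete and its charges are chosen.

Finally, give every agent a constant density on each cell of the last grid. These densities lie in $[2/3,4/3]$ and are consistent with all of the answers. Suppose, for contradiction, that the protocol outputs an envy-free allocation $A$. Its pieces are unions of cells.

\medskip\noindent\emph{Mapping the allocation backward.}
Undo the splits in reverse order, each time giving the merged cell to the owner of the far part. Just before undoing $y$, let $\chi_y(j)$ be $1$ if agent $j$ owns the near part but not the far part, $-1$ in the opposite case, and $0$ otherwise. For each $y$, at most one agent has $\chi_y=1$, and at most one has $\chi_y=-1$.

Undoing $y$ lowers the length of $j$'s piece by $\chi_y(j)|J_y|$. It lowers the excess $e_t$ of this piece by $\chi_y(j)h_y$ if $y$ is in block $t$, and leaves it unchanged otherwise. At the end all excesses are zero, so
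\[
e_t(A_j)=\sum_{y\text{ in block }t}\chi_y(j)h_y.
\]
If some coefficient in this sum is nonzero, call the largest charge $h$ with a nonzero coefficient the \emph{leading} charge. The charges are distinct powers of $\Gamma_t$, so $e_t(A_j)$ has the sign of the coefficient of $h$, and $h/2\le|e_t(A_j)|\le2h$.

\medskip\noindent\emph{Consequences of envy-freeness.}
Let $o$ be an agent outside all teams, and put
\[
s=|A_o|,\qquad u_j=V_j(A_j)-s,\qquad g_j=V_j(A_j)-|A_j|,\qquad U=\max_ju_j\ge0.
\]
Since $o$ envies no one, $g_j\ge u_j$ for all $j$. Agents outside all teams have $u_j=g_j=0$. Since no one envies $o$, the plus pair of team $t$ has $u_j\ge e_t(A_o)$, and the minus pair has $u_j\ge-e_t(A_o)$. Therefore
\begin{equation}
\label{eq:U}
|e_t(A_o)|\le U\ \text{ for all }t,\qquad|u_j|\le U\ \text{ for all }j.
\end{equation}
If $U=0$, then $\chi_y(o)=0$ for every $y$. Undoing all the splits then preserves the length of $o$'s piece, so $s\in\{0,1\}$. This is impossible, as every agent has a piece of positive length.

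So $U>0$, and it is attained by a member $i$ of some team $t$. The other member $i'$ of its pair has the same valuation, so $u_{i'}=U$ as well. Thus $g_i,g_{i'}\ge U>0$, and $e_t(A_i)$ and $e_t(A_{i'})$ are nonzero and have the same sign. Their leading charges have coefficients of the same sign, so they belong to different splits, and they differ by a factor of at least $\Gamma_t$. It follows that $\max(g_i,g_{i'})\ge\Gamma_tU/4$.

Let $g$ be the largest $g_j$ over the members of teams $t,\ldots,T+1$. Then
\begin{equation}
\label{eq:g}
U\le4g/\Gamma_t,\qquad\text{and}\qquad h/2\le g\le2h\ \text{ for a charge }h\text{ of some block }t'\ge t.
\end{equation}

Let $S$ be $o$'s piece after the blocks later than $t$ have been undone. If $y$ is in one of these blocks and $\chi_y(o)\ne0$, then $h_y\le2U$ by~\eqref{eq:U}. By~\eqref{eq:charge} and~\eqref{eq:g},
\[
|J_y|\le2U\Gamma_{t+1}^B=2U\Gamma_t/\Gamma_{t+1}\le8g/\Gamma_{T+1}.
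\]
Hence $\big||S|-s\big|\le8Mg/\Gamma_{T+1}$. (If $t=T+1$, then $S=A_o$.)

Now consider the number
\[
z=n|S|-1-\sum_{j\text{ in teams }1,\ldots,t-1}g_j.
\]
Each charge appears in at most two of the $g_j$, so $z\in\Omega_t\subseteq\Omega_{t'}$. On the other hand, the entire cake is allocated, so $\sum_j(g_j-u_j)=ns-1$, and therefore
\[
z=n(|S|-s)+\sum_{j\text{ in teams }t,\ldots,T+1}g_j-\sum_ju_j.
\]
The middle sum lies between $g-nU$ and $ng$, and the last has absolute value at most $nU$. Moreover,
\[
n\big||S|-s\big|+2nU\le(8nM+8n)g/\Gamma_{T+1}\le g/2.
\]
Thus $g/2\le z\le2ng$, and by~\eqref{eq:g}, $z\in[h/4,4nh]$. This contradicts the choice of the charge $h$ in~\eqref{eq:charge}, and completes the proof of the theorem. \qed

\end{document}
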